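\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Speh}{Speh}
\DeclareMathOperator{\Wh}{Wh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Twisted descent over function fields]{Twisted automorphic descent over function fields and the Gan--Gross--Prasad conjecture for orthogonal groups}
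\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a global function field of odd characteristic, we show that the twisted automorphic descent to an odd orthogonal group contains every locally distinguished representation with the expected parameter. As an application, we prove that local distinction and the non-vanishing of $L(\frac12,\pi\times\sigma)$ imply the non-vanishing of the Bessel period on $\Orth_{2n+1}\times\Orth_{2m}$, as predicted by the global Gan--Gross--Prasad conjecture. The ranks, the quadratic spaces and the ramification are arbitrary. The proof does not use the endoscopic classification or the local Gan--Gross--Prasad conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The automorphic descent of Ginzburg, Rallis and Soudry \cite{GRS} recovers a generic cusp form on a classical group from its transfer to a general linear group, as a Fourier coefficient of a residual Eisenstein series. In the twisted descent of \cite{JLXZ,JZ}, the inducing data also include a cuspidal representation $\sigma$ of a second classical group. The residue then exists when a central $L$-value is non-zero, and the cusp forms obtained from it have a non-zero Bessel period against $\sigma$.

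The main difficulty is to show that the twisted descent is not zero. This amounts to the implication from $L$-values to periods in the global Gan--Gross--Prasad conjecture \cite{GGP}. For unitary groups over number fields, the conjecture has been proved with relative trace formulas; see \cite{BPCZ}. For orthogonal groups over number fields, the opposite implication is treated in \cite{GJR,JZ}. The implication from $L$-values to periods is deduced in \cite{JZ} from a conjecture on Fourier coefficients of the residue. That conjecture is known when $\sigma$ lives on a two-dimensional space \cite{JLXZ}; see \cite{Yan} for $\mathrm{GSpin}$ groups. Recently Mao and Wan \cite{MaoWan} proposed a relative trace formula for the orthogonal case and proved its fundamental lemma. Chen and Wang \cite{CW} proved part of the unramified de Rham analogue in corank one, and they expect it to have consequences for unramified forms over function fields.

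In this paper we prove the non-vanishing of the twisted descent, and with it the implication from $L$-values to periods, for orthogonal groups of all ranks over function fields.

\subsection{Twisted automorphic descent to odd orthogonal groups}
Let $F$ be a global function field of odd characteristic, with ring of adeles $\A$. Let $V$ and $W$ be quadratic spaces over $F$ with $\dim V=2n+1$ and $\dim W=2m\ge2$. We assume that they are \emph{relevant}: the larger one is the sum of the smaller one, a line, and copies of the hyperbolic plane $\HH$. Either space may be the larger one.

A \emph{symplectic} (resp.\ \emph{orthogonal}) \emph{parameter} is an isobaric sum of distinct unitary cuspidal representations of general linear groups whose exterior (resp.\ symmetric) square $L$-functions have a pole at $s=1$. An irreducible admissible representation $\pi=\otimes_v\pi_v$ of an adelic orthogonal group is \emph{tempered with parameter $A$} if every $\pi_v$ is tempered and has local parameter $A_v$ in the sense of \S\ref{ss-par}. Every tempered cuspidal representation has a parameter (Lemma~\ref{lem-global}).

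Let $\sigma$ be an irreducible tempered cuspidal representation of $\Orth(W)(\A)$, with orthogonal parameter $B$. Let $A$ be a symplectic parameter of degree $2n$ such that $L(\half,A\times B)\ne0$. The Eisenstein series induced from $A|\det|^s\otimes\sigma$ then has a non-zero iterated residue $\CE_{A\otimes\sigma}$ at $s=\half$, on the group $\Orth(W\oplus\HH^{2n})$. Its Bessel coefficients form a space $\CD_V(\CE_{A\otimes\sigma})$ of functions on $\Orth(V)(F)\backslash\Orth(V)(\A)$, called the \emph{twisted automorphic descent}.

\begin{theorem}\label{thm-main}
With these assumptions the following hold.
\begin{enumerate}
\item The descent $\CD_{V'}(\CE_{A\otimes\sigma})$ is zero whenever $\dim V'<2n+1$.
\item The descent $\CD_V(\CE_{A\otimes\sigma})$ is cuspidal.
\item Let $\pi$ be an irreducible admissible representation of $\Orth(V)(\A)$ which is tempered with parameter $A$ and trivial on $-1\in\Orth(V)(F)$. Suppose that $\pi_v\otimes\sigma_v$ has a non-zero Bessel functional for every $v$. Then $\CD_V(\CE_{A\otimes\sigma})$ contains a subrepresentation isomorphic to $\pi$.
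\end{enumerate}
\end{theorem}

In part (3), the automorphy of $\pi$ is part of the conclusion.

\subsection{Application to the global Gan--Gross--Prasad conjecture}
For full orthogonal groups, \cite[Conjecture 24.1]{GGP} takes the following form.

\begin{conjecture}\label{conj}
Let $\pi$ and $\sigma$ be irreducible tempered cuspidal representations of $\Orth(V)(\A)$ and $\Orth(W)(\A)$, occurring with multiplicity one. The following are equivalent.
\begin{enumerate}
\item The Bessel period is non-zero on $\pi\otimes\sigma$.
\item Every $\pi_v\otimes\sigma_v$ has a non-zero Bessel functional, and $L(\half,\pi\times\sigma)\ne0$.
\end{enumerate}
\end{conjecture}

Here $L(s,\pi\times\sigma)$ is the Rankin--Selberg $L$-function of the two parameters.

\begin{theorem}\label{thm-GGP}
Let $\pi$ and $\sigma$ be irreducible tempered cuspidal representations satisfying condition $(2)$. Then the Bessel period is non-zero on $\pi'\otimes\sigma$ for some cuspidal representation $\pi'\cong\pi$. In particular, the implication $(2)\Rightarrow(1)$ of Conjecture~\ref{conj} holds over $F$ for all $n$ and $m$.
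\end{theorem}

\begin{corollary}\label{cor-SO}
The same holds for $\SO(V)\times\SO(W)$, provided that $\sigma$ is not isomorphic to its conjugate under $\Orth(W)(F)$.
\end{corollary}

\begin{remark}
We do not treat the implication $(1)\Rightarrow(2)$, or the refined formula of Ichino and Ikeda \cite{II}.
\end{remark}

We outline the proof. We start from a larger residue $\CE$, induced from $B|\det|\otimes A|\det|^{1/2}\otimes\sigma$, and take two descents in succession:
\[
\Orth(W\oplus\HH^{2n+2m})\ \rightsquigarrow\ \Orth(V\oplus\HH^{2m})\ \rightsquigarrow\ \Orth(W).
\]
The composite is governed by a Whittaker coefficient of a constant term of $\CE$, so it is non-zero. Hence the middle descent is non-zero. Its constant term along $\GL_{2m}$ is built from $\CD_V(\CE_{A\otimes\sigma})$, and we must show that this constant term does not vanish. Local distinction forces the local components of the middle descent to be certain Langlands quotients. A cusp form with such local components would give a maximal parabolic Eisenstein series with a double pole, which is impossible.

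\begin{remark}
Several of these ideas have precedents. Two successive descents were used by Ginzburg, Jiang and Soudry \cite{GJS} for symplectic groups. Detecting non-cuspidality through poles of Eisenstein series goes back to M\oe glin \cite{Moe08}, and Lemma~\ref{lem-speh} is in the spirit of \cite{Moe11}. The argument with $\SL_2$ and its torus in Section~\ref{s-double} is a local form of one in \cite[Proposition 3.3]{JLXZ} and \cite[\S6.2]{Yan}. The formulas in \S\S\ref{ss-exchange}--\ref{ss-leibniz} are known in characteristic zero \cite{GRS,JZ,MW12}. We include proofs because we need them in positive characteristic.
\end{remark}

Section~\ref{s-groups} collects facts on orthogonal groups and their representations. Section~\ref{s-descent} introduces the residual representations and the basic formulas for Bessel coefficients. In Section~\ref{s-vanishing} we prove parts (1) and (2) of Theorem~\ref{thm-main}. Section~\ref{s-double} computes the double descent, and Section~\ref{s-local} identifies the local descent. Part (3) is proved in Section~\ref{s-nonvanishing}, and the applications in Section~\ref{s-GGP}.

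\section{The orthogonal groups}\label{s-groups}

In local statements $F$ is a completion of the global field. We fix a non-trivial character $\psi$ of $F$, or of $F\backslash\A$, and write $[G]=G(F)\backslash G(\A)$.

\subsection{Bessel subgroups}
Let $U$ be a quadratic space. For $x\in U$ isotropic and $y\perp x$, define $T(x,y)\in\Orth(U)$ by
\[
T(x,y)v=v+\langle v,y\rangle x-\langle v,x\rangle y-\half\langle y,y\rangle\langle v,x\rangle x .
\]
It is additive in $y$, and $T(x,y)=T(y,-x)$ if $y$ is isotropic too.

Suppose that $U=U'\oplus Fw\oplus\HH^\ell$, and let $e_1,\dots,e_\ell,e_1^*,\dots,e_\ell^*$ be a hyperbolic basis of $\HH^\ell$. Put $e_{\ell+1}=w$ and $e_{\ell+1}^*=w/\langle w,w\rangle$. The \emph{chain} $(e_1,\dots,e_\ell;w)$ defines a unipotent group $N$, generated by the $T(e_i,y)$ with $i\le\ell$ and $y\perp e_1,\dots,e_i$, and a character
\[
\psi_N(T(e_i,y))=\psi(\langle y,e_{i+1}\rangle).
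\]
Both are normalized by $\Orth(U')$.

Globally, the Bessel coefficient of an automorphic form $\varphi$ is
\[
\CD_{U'}\varphi(g)=\int_{[N]}\varphi(ug)\psi_N^{-1}(u)\,du .
\]
Its integral over $[\Orth(U')]$ against a cusp form is the Bessel period.

Locally, let $X$ be a smooth representation of $\Orth(U)$. We write $J_{U'}X=X_{N,\psi_N}$ for the twisted coinvariants. For a representation $Y$ of the smaller group $\Orth(U')$, we let $J_UY$ be the representation compactly induced from $Y\otimes\psi_N^{-1}$. These functors are exact and do not depend on $\psi$ up to isomorphism. The space of Bessel functionals is
\[
\CB(X,Y)=\CB(Y,X)=\Hom(J_{U'}X,Y^\vee)=\Hom(J_UY,X^\vee).
\]
Irreducible representations of $\Orth(U)$ are self-dual \cite[Ch.~4]{MVW}. By \cite{Mezer} and \cite[\S15]{GGP},
\begin{equation}\label{eq-one}
\dim\CB(X,Y)\le1\qquad\text{for irreducible $X$ and $Y$.}
\end{equation}

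\subsection{Induced representations}\label{ss-induced}
Let $P_p$ be the stabilizer of an isotropic subspace of dimension $p$, and let $r_p$ be the normalized Jacquet functor along $P_p$. We write $\times$ and $\rtimes$ for normalized induction, and $\nu=|\det|$. A representation of $\GL_p$ has degree $p$. It has \emph{exponent} $x$ if its central character has absolute value $\nu^x$.

The letter $\delta$ denotes a unitary discrete series of a general linear group. The letters $\tau$ and $\beta$ denote products of these. For $\sigma$ irreducible and tempered, let
\[
X(\tau;\sigma)\subset\tau\nu^{-1/2}\rtimes\sigma,\qquad
E(\beta,\tau;\sigma)\subset\beta\nu^{-1}\times\tau\nu^{-1/2}\rtimes\sigma
\]
be the unique irreducible subrepresentations given by the Langlands classification; see \cite{BJ} for disconnected groups. Thus $X(\tau;\sigma)$ is also the unique irreducible quotient of $\tau^\vee\nu^{1/2}\rtimes\sigma$. We use four standard facts.

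\smallskip
(a) The exponents of $r_pX(\tau;\sigma)$ are at least $-\half$. The part with exponent $-\half$ embeds in a representation filtered by the modules $\kappa\nu^{-1/2}\otimes(\kappa'\nu^{-1/2}\rtimes\sigma)$. There is one such module for each way of dividing the factors of $\tau$ into a product $\kappa$ of degree $p$ and a product $\kappa'$. This follows from the geometric lemma and Casselman's criterion.

(b) The product $\delta\nu^x\times\delta'\nu^y$ is irreducible if $|x-y|<1$, or if $|x-y|=1$ and $\delta\not\cong\delta'$ \cite{Zel}. If $\delta=\mathrm{St}_a(\rho)$ with $\rho$ supercuspidal, there is an exact sequence
\[
0\to S_\delta\to\delta\nu^{-1/2}\times\delta\nu^{1/2}\to\Gamma_\delta\to0,
\qquad \Gamma_\delta=\mathrm{St}_{a+1}(\rho)\times\mathrm{St}_{a-1}(\rho).
\]
Here $S_\delta$ is unitary and not generic. The products $S_\delta\times\tau\nu^{\pm1/2}$ and $\Gamma_\delta\times\tau\nu^{\pm1/2}$ are irreducible. Indeed, only one multisegment lies strictly below that of $\delta\nu^{-1/2}\times\delta\nu^{1/2}\times\tau\nu^{\pm1/2}$, and it is the generic one, so this product has length two.

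(c) Let $\Speh(\delta,b)$ be the Langlands quotient of $\delta\nu^{(b-1)/2}\times\dots\times\delta\nu^{(1-b)/2}$, and extend the notation multiplicatively to $\tau$. The highest derivative of $\Speh(\delta,b)$ has order $\deg\delta$. For $S_\delta=\Speh(\delta,2)$ it is $\delta\nu^{-1/2}$; see \cite{LM}.

(d) Let $\kappa$ and $X$ be irreducible. Combine their Langlands data, replacing $\delta\nu^x$ by $\delta^\vee\nu^{-x}$ where necessary. For the tempered part, take any summand of the representation induced from the factors with $x=0$ and the tempered part of $X$. The resulting irreducible representation is a subquotient of $\kappa\rtimes X$ (cf.\ \cite{Tad}). To see this, expand $\kappa$ and $X$ in standard modules. Every term except the leading one has an exponent vector of smaller norm.

\subsection{Parameters and intertwining operators}\label{ss-par}
Let $Y$ be an irreducible tempered representation of $\Orth(U)$. The semisimple parameter \cite{GeL} of a constituent of $Y|_{\SO(U)}$ extends uniquely to a tempered $L$-parameter \cite[Theorem 1.2]{GHS}. For orthogonal groups this is proved in \cite[\S3.3]{GHS} in every odd characteristic.

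We regard this parameter as a tempered representation $\phi_Y$ of degree $2\lfloor\dim U/2\rfloor$. It is of symplectic type if $\dim U$ is odd, and of orthogonal type otherwise. If $Y\subset\tau\rtimes Y_0$, then $\phi_Y=\tau\times\phi_{Y_0}\times\tau^\vee$. Let $m(\delta,Y)$ be the multiplicity of $\delta$ in $\phi_Y$.

Let $M(s,\tau,Z):\tau\nu^s\rtimes Z\to\tau^\vee\nu^{-s}\rtimes Z$ be the standard intertwining operator. By \cite[Theorem 6.1]{GL} and multiplicativity, the Plancherel measure of $\delta\nu^s\otimes Y$ is, up to a monomial in $q^{-s}$,
\[
\mu(s)=\gamma(s,\delta\times\phi_Y)\,\gamma(-s,\delta^\vee\times\phi_Y)\,\gamma(2s,\delta,R)\,\gamma(-2s,\delta^\vee,R).
\]
Here $R=\Sym^2$ if $\dim U$ is odd, and $R=\wedge^2$ otherwise.

Put $\epsilon=1$ if $\delta$ is self-dual, and $\epsilon'=1$ if $\delta$ is self-dual of the type opposite to $\phi_Y$. Otherwise let these numbers be $0$. On the imaginary axis $M^*M=\mu^{-1}$ \cite{Wal}. Therefore
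\begin{equation}\label{eq-pole}
M(s,\delta,Y)\text{ has a pole of order exactly }m(\delta,Y)+\epsilon'\text{ at }s=0.
\end{equation}
In the same way, the operator $\tau\nu^s\times\tau'\to\tau'\times\tau\nu^s$ has at $s=0$ a pole of the same order as $L(s,\tau\times\tau'^\vee)$, with invertible leading term. For tempered data, all these operators are holomorphic and non-zero when $\operatorname{Re}s>0$.

Let $p=\deg\delta$. The \emph{$\delta$-part} of a Jacquet module is the generalized eigenspace of the Bernstein center of $\GL_p$ for the character by which it acts on $\delta$. On this part the operator $z=\varpi-\omega_\delta(\varpi)$ is nilpotent, where the uniformizer $\varpi$ is viewed in the center of $\GL_p$. Let $b(\delta,Y)$ be the least $b\ge0$ such that $z^b$ kills the $\delta$-part of $r_pY$.

\begin{lemma}\label{lem-jordan}
\begin{enumerate}
\item If $\delta$ is self-dual of the type of $\phi_Y$ and $m(\delta,Y)=0$, then $\delta\rtimes Y$ is reducible.
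\item We have $m(\delta,Y)+\epsilon'\le b(\delta,Y)+\epsilon$. In particular, the parameter of a discrete series is a product of distinct self-dual factors.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq-pole}, $M(0,\delta,Y)$ is defined. It is not a scalar, since it sends some section supported in the open cell to a section that is non-zero at the identity.

(2) The operator $M(s,\delta^\vee,Y)$ corresponds to a map $r_p(\delta^\vee\nu^s\rtimes Y)\to\delta\nu^{-s}\otimes Y$. This map is holomorphic on the submodule given by the open cell. Take an element of the Bernstein center, with coefficients in $\mathbb C[q^{\pm s}]$, which kills the quotient by this submodule. The order of the pole at $s=0$ is at most the order of vanishing of its value at $\delta\nu^{-s}$.

We construct such an element as a product over the other cells. At $s=0$ all but two of them have positive exponents, and these contribute no zero. The closed cell $\delta^\vee\nu^s\otimes Y$ contributes a zero of order $\epsilon$. On the remaining cell $\GL_p$ acts through $r_pY$, and this contributes a zero of order $b(\delta,Y)$. Now use \eqref{eq-pole}. For a discrete series, $b(\delta,Y)=0$.
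\end{proof}

The theory of Eisenstein series \cite{MW95} applies to $\Orth(U)$ after restricting translates of forms to $\SO(U)$. We use the following fact \cite[IV.1.11, IV.3]{MW95}.
\begin{equation}\label{eq-simple}
\parbox{0.82\textwidth}{For unitary cuspidal $\tau$ and $\Sigma$, the global operator $M(s,\tau,\Sigma)$ has at most a simple pole at a real point $s>0$, and no pole there unless $\tau$ is self-dual.}
\end{equation}

\begin{lemma}\label{lem-global}
A tempered cuspidal representation $\sigma$ of $\Orth(U)(\A)$ has a symplectic or an orthogonal parameter, according as $\dim U$ is odd or even.
\end{lemma}

\begin{proof}
By \cite{VLaf,LLaf,GeL}, there is an isobaric sum $B$ of unitary cuspidal representations with $B_v=\phi_{\sigma_v}$ for all $v$. It comes from a Galois representation of the stated type. If $\tau$ occurs $j$ times in $B$, then the Gindikin--Karpelevich formula shows that $M(s,\tau^\vee,\sigma)$ has a pole of order $j$ at $s=1$. By \eqref{eq-simple}, the summands of $B$ are distinct and self-dual. Hence each has the type of $B$.
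\end{proof}

\section{Twisted automorphic descent}\label{s-descent}

\subsection{The residual representations}
Let $\sigma$, $A=\boxplus A_i$ and $B=\boxplus B_j$ be as in Theorem~\ref{thm-main}. Then $L(\half,A_i\times B_j)\ne0$ for all $i$ and $j$. For subsums $A'\subset A$ and $B'\subset B$, form the Eisenstein series induced from
\[
\bigotimes_{B_j\subset B'}B_j\nu^{s_j}\otimes\bigotimes_{A_i\subset A'}A_i\nu^{t_i}\otimes\sigma .
\]
Multiply it by $\prod(s_j-1)\prod(t_i-\half)$ and evaluate at $s_j=1$, $t_i=\half$. Call the resulting space $\CE(A',B')$. Thus $\CE_{A\otimes\sigma}=\CE(A,\emptyset)$.

\begin{proposition}\label{prop-residue}
\begin{enumerate}
\item The space $\CE(A',B')$ is square-integrable and isomorphic to $\otimes_vE(B'_v,A'_v;\sigma_v)$.
\item Its constant term along $P_p$ lies in a sum of spaces $\CK\rtimes\CE(A'',B'')$ with $A''\subset A'$ and $B''\subset B'$. Here $\CK$ is the irreducible representation $(A'-A'')\nu^{-1/2}\boxplus(B'-B'')\nu^{-1}$ of $\GL_p(\A)$, realized by Eisenstein series. It has a non-zero Whittaker coefficient.
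\item This constant term is non-zero for $p=\deg A'+\deg B'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Decompose the intertwining operators in the constant terms into operators of rank one. Those inside general linear groups are holomorphic at our point, since the cuspidal factors are distinct. The operator changing the sign of $s_j$ has a simple pole, coming from $L(s_j,B_j\times B)$. The one changing the sign of $t_i$ has a simple pole, coming from $L(t_i,A_i\times B)L(2t_i,A_i,\wedge^2)$.

Hence the residue exists, and only the Weyl elements that change all the signs contribute to it. All cuspidal exponents are therefore negative, which gives square-integrability \cite[I.4.11]{MW95}.

The surviving operators factor through the shortest one. The residue of the latter is a non-zero multiple of the product of the local operators, normalized at the unramified places. The local inducing representations of the general linear group are irreducible by (b). So the image is the product of the Langlands quotients. This proves (1) and (3).

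Part (2) is the formula for constant terms \cite[II.1.7]{MW95}, with the same Weyl elements surviving. The Whittaker coefficient of $\CK$ is a product of Jacquet integrals divided by values at $1$ and $\frac32$ of Rankin--Selberg $L$-functions of distinct self-dual representations. These values are finite.
\end{proof}

\subsection{Root exchange}\label{ss-exchange}
We use a variant of \cite[Lemma 7.1]{GRS}. Let $H$ be a unipotent group, possibly extended by $\mu_2$, with a character $\chi$. Let $K$ be a unipotent group normalized by $H$, such that $H\cap K$ is normal in $K$ and the quotient is a vector group. The characters of $K$ that agree with $\chi$ on $H\cap K$ form an affine space $\Omega$, on which $H$ acts. Globally all characters are taken to be automorphic.

Let $\eta\in\Omega$ have stabilizer $H_\eta$. We assume that $H_\eta\backslash H$ is identified with a closed subvariety of $\Omega$ whose rational points form one orbit.

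\begin{lemma}\label{lem-exchange}
Let $X$ be a smooth representation, or globally a space of automorphic forms stable under translation. Suppose that its coinvariants, or Fourier coefficients, along $K$ vanish for every character in $\Omega$ outside the orbit of $\eta$. Locally, integration over $H_\eta\backslash H$ gives an isomorphism $X_{H,\chi}\cong X_{H_\eta K,\chi\eta}$. Globally,
\[
\varphi^{H,\chi}(g)=\int_{H_\eta(\A)\backslash H(\A)}\varphi^{H_\eta K,\chi\eta}(hg)\chi^{-1}(h)\,dh ,
\]
and one of the two coefficients vanishes on $X$ if and only if the other does.
\end{lemma}

\begin{proof}
Locally, $X_{H\cap K,\chi}$ is the space of compactly supported sections of an equivariant sheaf on $\Omega$. The sheaf is supported on one closed orbit, so this space is compactly induced from $X_{K,\eta}$. Now take coinvariants under $H$.

Globally, expand along $K$ and unfold. The integrand has compact support because $\varphi$ is smooth. Convolution along $K(\A)$ multiplies it by an arbitrary test function of $h^{-1}\eta$. This gives the last assertion.
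\end{proof}

An element normalizing all the data commutes with these maps, up to its modulus on $H_\eta\backslash H$. When $H$ is transitive on $\Omega$, the vanishing hypothesis is empty, and we speak of \emph{exchanging} $H_\eta\backslash H$ for $K/(H\cap K)$.

\subsection{Constant terms of Bessel coefficients}
Let $U=U'\oplus Fw\oplus\HH^\ell$ and $U'=U''\oplus\HH^p$. Let $G_i$ be the Gelfand--Graev representation of $\GL_i$.

\begin{proposition}\label{prop-constant}
\begin{enumerate}
\item The module $r_pJ_{U'}X$ has a filtration with pieces
\[
(J_{U''}r_{p-i}X)\nu^{1/2}\times G_i\qquad(0\le i\le p).
\]
Here $J$ acts on the orthogonal factor, while the twist and the product concern the general linear factor. The piece $i=0$ is a quotient.
\item Suppose that $J_{U_0}X=0$ whenever $\dim U_0<\dim U'$. Then only the piece $i=0$ occurs.
\item If one local component of an automorphic representation satisfies the hypothesis of $(2)$, then its forms satisfy
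\[
(\CD_{U'}\varphi)_{P_p}(ag)=|\det a|^{-\ell}\int\CD_{U''}(\varphi_{P_p})(a\lambda g)\,d\lambda\qquad(a\in\GL_p(\A)).
\]
Here $\lambda$ runs over an adelic vector group centralizing $\Orth(U'')$. The integrand has compact support, uniformly in $a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $I\subset U'$ be the isotropic subspace defining $P_p$, with dual $I^*$. For $i=\ell,\dots,1$, exchange $T(e_i,I^*)$ for $T(I,e_{i+1}^*)$. The total modulus is $|\det|^{-\ell}$. The resulting group is generated by the group of the chain in $I^\perp/I$ and by the $T(I,y)$ with $y\perp I+Fe_1$.

The group $\GL(I)\ltimes T(I,e_1^*)$ acts on the coinvariants. It is the mirabolic subgroup of $\GL_{p+1}$. Take the Bernstein--Zelevinsky filtration \cite[\S3]{BZ} and restrict it to $\GL_p$. In the $i$th piece the chain is lengthened by $i$ vectors of $I$, and the Jacquet module is taken along the other $p-i$. Comparing modulus characters gives the twist $\nu^{1/2}$. This proves (1).

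For $i>0$, part (1) shows that $J_{U''}r_{p-i}X$ is, up to twist, a quotient of $r_{p-i}J_{U''\oplus\HH^{p-i}}X$. This proves (2). Globally we make the same exchanges. By (2), only the constant Fourier coefficient along $T(I,e_1^*)$ survives, and (3) follows.
\end{proof}

\subsection{Bessel modules of induced representations}\label{ss-leibniz}
Let $\kappa$ and $X$ be representations of $\GL_p$ and $\Orth(U)$, and suppose that $U\oplus\HH^p=U'\oplus Fw\oplus\HH^\ell$. Write $\kappa^{(t)}$ for the normalized derivative.

\begin{proposition}\label{prop-leibniz}
The module $J_{U'}(\kappa\rtimes X)$ has a filtration with pieces
\[
\kappa^{(t)}\nu^{1/2}\rtimes J_{U'_t}X,
\]
one for each $0\le t\le p$ such that $U'$ can be written as $U'_t\oplus\HH^{p-t}$.
\end{proposition}

\begin{proof}
We consider the orbits of $\Orth(U')N$ on isotropic subspaces $I$ of dimension $p$. An orbit contributes only if $\psi_N$ is trivial on every $T(x,y)\in N$ with $x\in I$ and $y\in I^\perp$. Put $E_i=\langle e_1,\dots,e_i\rangle$, and let $i\le\ell$.

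If $I$ meets $E_i\setminus E_{i-1}$, this condition gives $e_{i+1}\in I+E_i$. Continuing, we would find an anisotropic vector in $I$. Hence $I\cap E_{\ell+1}=0$. Likewise, if $I^\perp$ meets $E_i\setminus E_{i-1}$, then $e_{i+1}\in I^\perp+E_i$. By Witt's theorem, the contributing orbits are represented by
\[
\langle e_1^*,\dots,e_t^*\rangle\oplus I'\quad(0\le t\le\ell),
\qquad\langle e_1^*,\dots,e_\ell^*,w+w'\rangle\oplus I'.
\]
Here $I'\subset U'$ is isotropic, and $w'\in U'\cap I'^\perp$ has norm $-\langle w,w\rangle$.

For an orbit of the first kind, the stabilizer in $N$ takes the $t$th derivative of $\kappa$. It also takes the coinvariants of $X$ for the chain $(e_{t+1},\dots,e_\ell;w)$. The stabilizer in $\Orth(U')$ is the parabolic subgroup attached to $I'$. This gives the piece with index $t$.

For the last orbit, the stabilizer in $N$ turns $\kappa$ into a representation of the mirabolic subgroup of $\GL_{p-\ell}$. Its Bernstein--Zelevinsky filtration gives the pieces with $t>\ell$.

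If $D=\dim U+2p$, the twist on $\GL_{p-t}$ has in every case the exponent
\[
\tfrac{D-p-1}2+\tfrac t2-\ell-\tfrac{(D-2\ell-1)-(p-t)-1}2=\half .\qedhere
\]
\end{proof}

The next corollary is due to M\oe glin and Waldspurger \cite{MW12} in characteristic zero. The auxiliary supercuspidal representation is used as in \cite[\S15]{GGP}.

\begin{corollary}\label{cor-MW}
Let $Z$ be tempered of finite length, and let $s\ge0$. Whichever of the spaces is larger, $\CB(\tau\nu^s\rtimes X,Z)$ embeds in $\CB(X,Z)$. If $\rho$ is supercuspidal of large degree, then $\CB(\rho\rtimes X,Z)\cong\CB(X,Z)$.
\end{corollary}

\begin{proof}
For $\rho$ only the piece $t=p$ occurs, which gives the second assertion. For the first, we may then replace $\tau$ by $\rho\times\tau$, so that the induced representation lives on the larger space. The pieces with $t<p$ are induced from exponents at least $\half$. By second adjointness they have no non-zero map to the tempered representation $Z^\vee$.
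\end{proof}

\begin{corollary}\label{cor-unfold}
Let $\xi$ and $\sigma$ be cuspidal representations of $\Orth(U')(\A)$ and $\Orth(U)(\A)$, and suppose that the Bessel period vanishes on $\xi\otimes\sigma$. Then the Bessel period of $\xi$ against any Eisenstein series induced from $\kappa\nu^s\otimes\sigma$, with $\kappa$ automorphic, is zero.
\end{corollary}

\begin{proof}
Cusp forms have compact support, so it suffices to treat large $\operatorname{Re}s$. Unfold over the orbits in the proof of Proposition~\ref{prop-leibniz}. For the last orbit, also expand the form in $\kappa$ along the mirabolic subgroup. A term with index $t<p$ factors through the constant term of $\xi$ along $P_{p-t}$. The term with $t=p$ has a Bessel period of $\xi\otimes\sigma$ as an inner integral.
\end{proof}

\section{Vanishing property and cuspidality}\label{s-vanishing}

\subsection{Vanishing of twisted Jacquet modules}
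Here $F$ is local and $\sigma$ is an irreducible tempered representation of an even orthogonal group. For a non-zero representation $X$ of $\Orth(U)$, let $d(X)$ be the least dimension of a relevant space $U'$ with $J_{U'}X\ne0$. Then $d(X)\le\dim U+1$, and $d$ does not decrease on passing to a subquotient. Proposition~\ref{prop-leibniz} and (c) give
\begin{equation}\label{eq-d}
d(\Speh(\tau,b)\nu^x\rtimes X)\ge d(X)+2(b-1)\deg\tau,\qquad d(\tau\rtimes X)=d(X).
\end{equation}

\begin{lemma}\label{lem-speh}
Let $\tau$ be a product of distinct self-dual discrete series, one of which is $\delta$. Then $S_\delta\rtimes X(\tau;\sigma)$ is a quotient of $(\tau\times\delta\times\delta)\nu^{1/2}\rtimes\sigma$.
\end{lemma}

\begin{proof}
Write $S=S_\delta$. We claim that the operator $\tau\nu^s\times S\to S\times\tau\nu^s$ has a simple pole at $s=\half$. Embed $S$ in $\delta\nu^{-1/2}\times\delta\nu^{1/2}$. Moving $\tau\nu^s$ past $\delta\nu^{-1/2}$ is holomorphic at $s=\half$. By (b), the kernel there is irreducible and generic, so it does not meet $\tau\nu^{1/2}\times S$. Moving past $\delta\nu^{1/2}$ has a simple pole with invertible residue. This proves the claim, and the residue is an isomorphism by (b). By duality, the same holds for $S\times\tau\nu^{-s}\to\tau\nu^{-s}\times S$.

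The operator $M(s,\tau,S\rtimes\sigma)$ is composed of these two operators and $M(s,\tau,\sigma)$. Hence the value of $(s-\half)^2M(s,\tau,S\rtimes\sigma)$ at $s=\half$ has image isomorphic to $S\rtimes X(\tau;\sigma)$.

The unitary representation $S\rtimes\sigma$ is a direct sum of irreducible representations $Z$, and the operator is the direct sum of the $M(s,\tau,Z)$. The Jacquet modules of $S\rtimes\sigma$ are contained, up to semisimplification, in those of $(\delta\times\delta)\nu^{-1/2}\rtimes\sigma$. So the Langlands subrepresentation data of $Z$ consist of $j\le2$ copies of $\delta\nu^{-1/2}$, some factors with exponents in $(-\half,0)$, and a tempered part. Moreover $j=2$ for at most one summand, and that summand is $X(\delta\times\delta;\sigma)$.

Factoring $M(s,\tau,Z)$ according to these data shows that its pole at $s=\half$ has order at most $j$. Only the summand with $j=2$ can therefore contribute to the image.
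\end{proof}

\begin{proposition}\label{prop-dX}
If $\tau$ is of symplectic type, then $d(X(\tau;\sigma))\ge\deg\tau+1$.
\end{proposition}

\begin{proof}
Write $\tau=\tau_1\times\tau_1^\vee\times\tau_2$, where $\tau_2$ is a product of distinct symplectic discrete series. By (d), $X(\tau;\sigma)$ is a subquotient of $\Speh(\tau_1,2)\rtimes X(\tau_2;\sigma)$. By \eqref{eq-d} we may assume that $\tau=\tau_2$.

Put $X=X(\tau;\sigma)$, and let $U'$ realize $d(X)$. We may assume that $U'$ is smaller than the space of $X$. By Proposition~\ref{prop-constant}(2) and (a), the center of $\GL_p$ acts finitely on $r_pJ_{U'}X$, with non-negative exponents. A minimal non-zero Jacquet module of $J_{U'}X$ is cuspidal, so it has an irreducible quotient. By Frobenius reciprocity, $J_{U'}X$ has a non-zero quotient of finite length. Hence it has an irreducible quotient $Y$, and $Y$ is tempered.

Let $\delta$ be a factor of $\tau$, of degree $p$. Since $U'$ is minimal, Proposition~\ref{prop-leibniz} and (c) give
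\[
J_{U'\oplus\HH^p}(S_\delta\rtimes X)\cong\delta\rtimes J_{U'}X .
\]
This module maps onto $\delta\rtimes Y$. By Lemma~\ref{lem-speh}, Corollary~\ref{cor-MW} and \eqref{eq-one},
\[
\dim\operatorname{End}(\delta\rtimes Y)\le\dim\CB(S_\delta\rtimes X,\delta\rtimes Y)\le\dim\CB(\sigma,\delta\rtimes Y)\le\dim\CB(\sigma,Y)\le1.
\]
Thus $\delta\rtimes Y$ is irreducible, and $\delta$ occurs in $\phi_Y$ by Lemma~\ref{lem-jordan}(1). This holds for every factor of $\tau$, so $\dim U'-1\ge\deg\tau$.
\end{proof}

\begin{proposition}\label{prop-dE}
Let $\tau$ be of symplectic type, and let $\beta$ be a subproduct of $\phi_\sigma$ of orthogonal type. If $E=E(\beta,\tau;\sigma)$ is unitary, then $d(E)\ge\deg\tau+2\deg\beta+1$.
\end{proposition}

\begin{proof}
Write $\beta=\beta_1\times\beta_1^\vee\times\beta_2$, where $\beta_2$ is a product of distinct orthogonal discrete series. By the last assertion of Lemma~\ref{lem-jordan}, we have $\sigma\subset\beta_1\rtimes\sigma_0$ for some tempered $\sigma_0$. By \eqref{eq-d}, it suffices to bound $d(E')$ for each irreducible summand $E'$ of the unitary representation $\beta_2\rtimes E$.

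Apply (b) to $\delta\times\delta\nu^{-1}$ for each factor $\delta$ of $\beta_2$. We obtain a decomposition $\beta_2=\beta_3\times\beta_4$ and an embedding
\[
E'\subset(\beta_1\times\beta_1^\vee)\nu^{-1}\times\Speh(\beta_3,2)\nu^{-1/2}\times\tau'\nu^{-1/2}\rtimes\sigma .
\]
Here $\tau'$ is the product of $\tau$ and the $\Gamma_\delta$ for $\delta$ in $\beta_4$. It is of symplectic type, and has degree $\deg\tau+2\deg\beta_4$.

Embed $\Speh(\beta_3,2)\nu^{-1/2}$ in $\beta_3\nu^{-1}\times\beta_3$, and move $\beta_3$ past $\tau'\nu^{-1/2}$. It follows that $E'=E(\beta_1\times\beta_1^\vee\times\beta_3,\tau';\sigma_1)$ for a summand $\sigma_1$ of $\beta_3\rtimes\sigma$. By (d), $E'$ is a subquotient of
\[
\Speh(\beta_1,3)\times\Speh(\beta_3,2)\nu^{-1/2}\rtimes X(\tau';\sigma_0).
\]
By \eqref{eq-d} and Proposition~\ref{prop-dX},
\[
d(E')\ge4\deg\beta_1+2\deg\beta_3+\deg\tau'+1=\deg\tau+2\deg\beta+1.\qedhere
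\]
\end{proof}

\subsection{Vanishing and cuspidality of the descent}
We return to the global setting. The local components of $\CE(A',B')$ are unitary by Proposition~\ref{prop-residue}. Hence
\begin{equation}\label{eq-small}
d(\CE(A',B')_v)\ge\deg A'+2\deg B'+1\qquad\text{for every }v.
\end{equation}
For $B'\subset B$, let $\CD(B')$ be the descent of $\CE(A,B')$ to $V\oplus\HH^{\deg B'}$.

\begin{proposition}\label{prop-tower}
The constant term of $\CD(B')$ along $P_p$ lies in the sum of the spaces $(B'-B'')\nu^{-1/2}\rtimes\CD(B'')$, where $B''\subset B'$ and $\deg(B'-B'')=p$. The space $\CD(B')$ is a direct sum of irreducible square-integrable automorphic representations.
\end{proposition}

\begin{proof}
By \eqref{eq-small}, Proposition~\ref{prop-constant}(3) applies. Combine it with Proposition~\ref{prop-residue}(2). The term indexed by $(A'',B'')$ involves a descent of $\CE(A'',B'')$ to a space of dimension
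\[
\deg A''+2\deg B''+1-\deg(A-A'').
\]
By \eqref{eq-small}, this term vanishes unless $A''=A$. This proves the first assertion.

A function of fixed level agrees with its constant term far out in the corresponding cusp \cite[I.2.7]{MW95}. The center of $\GL_p(\A)$ acts on our constant terms through finitely many characters. So a function of fixed level in $\CD(B')$ is determined by its values on a fixed compact set, and $\CD(B')$ is admissible. All exponents equal $-\half$, so $\CD(B')$ is square-integrable \cite[I.4.11]{MW95}. Being admissible and unitary, it is semisimple.
\end{proof}

Taking $B'=\emptyset$ in \eqref{eq-small} and in Proposition~\ref{prop-tower} proves parts (1) and (2) of Theorem~\ref{thm-main}.

\section{The double descent}\label{s-double}

Put $k=2n+2m$ and $\ell=n+m-1$. Put $U=W\oplus\HH^k$ and $U'=V\oplus\HH^{2m}$. Since $V$ and $W$ are relevant, we can write
\[
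U=U'\oplus Fw\oplus\HH^\ell,\qquad U'=W\oplus Fw'\oplus\HH^{\ell+1},\qquad\langle w',w'\rangle=-\langle w,w\rangle .
\]
Let $(e_1,\dots,e_\ell;w)$ and $(f_1,\dots,f_{\ell+1};w')$ be the two chains, with groups $N$ and $N'$.

Let $\iota$ act by $1$ on $U'$ and by $-1$ on its orthogonal complement. It preserves $\psi_N$ and generates a copy of $\mu_2$. For a character $\varepsilon$ of this group, we write $J^\varepsilon_{U'}$ and $\CD_{U'}^\varepsilon$ for the corresponding components. Let $\Wh$ denote Whittaker coinvariants on $\GL_k$.

\begin{proposition}\label{prop-double}
\begin{enumerate}
\item Let $X$ be a local representation of $\Orth(U)$ with $d(X)\ge\dim U'$. For each $\varepsilon$, we have $J_WJ_{U'}^\varepsilon X\cong\Wh(r_kX)$ as representations of $\Orth(W)$. The center of $\GL_k$ acts on $\Wh(r_kX)$ by a single character.
\item Let $\CE$ be an automorphic representation with a local component as in $(1)$. Suppose that its constant term along $P_k$ has a non-zero Whittaker coefficient. Then $\CD_W\CD^\varepsilon_{U'}(\CE)\ne0$ for every automorphic character $\varepsilon$ of $\mu_2(\A)$.
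\end{enumerate}
\end{proposition}

\begin{proof}
Steps 1 and 2 apply both locally and globally.

\emph{Step 1: interlacing the chains.} Write $(e_a\leftarrow f_b)=T(e_a,Ff_b^*)$ and $(f_b\leftarrow e_a)=T(f_b,Fe_a^*)$. For $-1\le c\le\ell-1$, define a group $H_c$ by modifying $NN'\mu_2$ as follows. Keep $(e_a\leftarrow f_b)$ only when $a-b\le c$. Adjoin $(f_b\leftarrow e_a)$, with the trivial character, when $a-b\ge c+2$ and $a\le\ell+1$. Thus $H_{\ell-1}=NN'\mu_2$.

For $c\ge0$ and $1\le b,b'\le\ell-c$, the character pairs $(e_{b+c}\leftarrow f_b)$ with $(f_{b'}\leftarrow e_{b'+c+1})$ through their commutator. The pairing is non-trivial exactly when $b'=b$ or $b'=b-1$. It is therefore triangular and perfect. Lemma~\ref{lem-exchange} replaces $H_c$ by $H_{c-1}$, and we arrive at $H_{-1}$.

We describe this group in a more general form. Let $(x,x')$ be a basis of the hyperbolic plane $\langle w,w'\rangle$, and now put $e_{\ell+1}=x$. Let $N_0$ be the unipotent radical attached to the flag with successive planes $\langle f_i,e_i\rangle$, $1\le i\le\ell$. Give it the character
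\[
T(f_i,y)\mapsto\psi(\langle y,f_{i+1}\rangle),\qquad T(e_i,y)\mapsto\psi(\langle y,e_{i+1}\rangle).
\]
Let $H(x)$ be generated by $N_0$ and the $T(f_{\ell+1},y)$ with $y\in W+\langle w,w'\rangle$ and $y\perp x$. On the latter elements take the character $\psi(\langle y,x'\rangle)$. For $(x,x')=(w,w')$ we have $H_{-1}=H(w)\mu_2$.

\emph{Step 2: completing the rows.} We extend $f_1,\dots,f_{\ell+1}$ to a basis $f_1,\dots,f_k$ of an isotropic subspace orthogonal to $W$. \emph{Row $j$} is the group of the $T(f_j,y)$ with $y\perp f_1,\dots,f_j$. We view its characters as vectors. For $j=1,\dots,k-1$, we apply Lemma~\ref{lem-exchange} with $K$ the product of the first $j$ rows, and with $\eta$ given by $f_{j+1}$ on row $j$. Put $E_i=\langle e_1,\dots,e_i\rangle$. There are three ranges of $j$.
\begin{itemize}
\item For $j\le\ell$, the current group meets row $j$ in the $T(f_j,y)$ with $y\perp E_j$. Thus $\Omega=f_{j+1}+E_j$, and $T(E_j,f_{j+1}^*)$ acts simply transitively on it.
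\item For $j=\ell+1$, we have $\Omega=x'+Fx+E_\ell$. Let $f_{\ell+2}$ be an isotropic vector in $x'+Fx$. Then $\langle f_{\ell+2},x\rangle\ne0$. For $(x,x')=(w,w')$, the isotropic vectors of $\Omega$ are $w'\pm w+E_\ell$. They form one orbit, because $\iota$ exchanges the two signs.
\item For $j=k-i$ with $i=\ell,\dots,1$, the current group meets row $j$ in $T(f_j,E_i)$, modulo earlier rows. Its character there is non-trivial on $T(f_j,Fe_i)$ only. Thus $\Omega=c_ie_i^*+E_i+W$ with $c_i\ne0$. The isotropic vectors form one orbit under $T(e_i,E_{i-1}+W)$. We take $f_{j+1}=c_ie_i^*$.
\end{itemize}
In the last two ranges, an anisotropic vector of $\Omega$ defines a chain of length $j\ge\ell+1$. Such a chain does not occur, because $d(X)\ge\dim U'$. So the lemma applies at every stage.

We end with the product of the first $k-1$ rows, with the character given by $f_2,\dots,f_k$. A further integration over row $k$ gives the Whittaker coefficient of the constant term along $P_k$. This proves (2). Locally we obtain $J_WJ^\varepsilon_{U'}X\cong\Phi$, where $\Phi$ is the space of twisted coinvariants of the first $k-1$ rows.

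\emph{Step 3: the center of $\GL_k$.} Now let $x$ and $x'$ be isotropic with $\langle x,x'\rangle=1$. The only isotropic vector in $x'+Fx$ is $x'$. So Step 2, without $\mu_2$, gives $X_{H(x)}\cong\Phi$, where we omit the character from the notation.

Let $\SL_2$ act diagonally on the planes $\langle f_i,e_i\rangle$ for $1\le i\le\ell+1$, dually on the dual planes, and trivially on $W$. It preserves $N_0$ and its character. It also acts on the Heisenberg group generated by $T(f_{\ell+1},W)$ and $T(x,W)$, whose center is $T(f_{\ell+1},Fx)$.

By the Stone--von Neumann theorem, the twisted coinvariants of $X$ under $N_0$ and this center have the form $\omega\otimes\Theta$. Here $\omega$ is the Weil representation and $\Theta$ is a smooth representation of $\SL_2$; recall that $\dim W$ is even. The coinvariants of $\omega$ under $T(f_{\ell+1},W)$ form a line. So $X_{H(x)}$, as a representation of the Borel subgroup, is the twist of $\Theta$ by a character of the torus.

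The unipotent elements of this Borel subgroup are $u(t):e_i\mapsto e_i+tf_i$. Adjoin them to $H(x)$ with the character $\psi(at)$, where $a\ne0$, and repeat Step 2. The first range is unchanged. In the second, $\Omega$ becomes $x'+ax+E_\ell$, which consists of anisotropic vectors. These coinvariants therefore vanish.

Hence the $u(t)$ act trivially on $\Theta$, and so does all of $\SL_2$. The torus of $\SL_2$ thus acts by a character on $X_{H(x)}$, and consequently on $\Phi$. This torus is the center of $\GL(\langle f_1,\dots,f_k\rangle)$. It scales row $k$, so row $k$ acts trivially on $\Phi$. We conclude that $\Phi=\Wh(r_kX)$, up to the normalizing twist.
\end{proof}

\section{The local descent}\label{s-local}

In this section $F$ is local. In the first proposition, either of the two spaces may be the odd-dimensional one.

\begin{proposition}\label{prop-lift}
Let $X_0$ and $Y$ be irreducible and tempered, with $\CB(X_0,Y)\ne0$. Then $\CB(X(\tau;X_0),Y)\ne0$ for every subproduct $\tau$ of $\phi_Y$.
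\end{proposition}

\begin{proof}
Let $\rho$ be a unitary supercuspidal representation of large degree. By Corollary~\ref{cor-MW}, some summand $X_1$ of $\rho\rtimes X_0$ satisfies $\CB(X_1,Y)\ne0$. Also $X(\tau;X_1)$ is a quotient of $\rho\rtimes X(\tau;X_0)$. Using the corollary again, we may replace $X_0$ by $X_1$. So we assume that $X_0$ lives on the larger space. Let $U_0$ be the space of $Y$.

We use induction on the number of factors of $\tau$. Write $\tau=\delta\times\tau'$, and put $p=\deg\delta$ and $X=X(\tau;X_0)$. Then $X\subset\delta\nu^{-1/2}\rtimes X(\tau';X_0)$. Put $\mathcal J=J_{U_0\oplus\HH^p}X$. By Proposition~\ref{prop-constant}(1) and induction, there are surjections
\[
r_p\mathcal J\to(J_{U_0}r_pX)\nu^{1/2}\to\delta\otimes J_{U_0}X(\tau';X_0)\to\delta\otimes Y .
\]
Hence $\mathcal J$ maps onto an irreducible summand $Z$ of $\delta\rtimes Y$. So $r_p\mathcal J$ maps onto the $\delta$-part $Q$ of $r_pZ$.

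We compare the action of $z$ on the two sides. Since $m(\delta,Z)=m(\delta,Y)+1+\epsilon$, Lemma~\ref{lem-jordan}(2) shows that $z^{m(\delta,Y)}Q\ne0$. On the other hand, $\delta$ occurs at most $m(\delta,Y)$ times in $\tau$. By (a), $z^{m(\delta,Y)}$ kills the $\delta$-part of $(r_pX)\nu^{1/2}$. So the map $r_p\mathcal J\to Q$ does not factor through the piece $i=0$.

It follows that some piece with $i>0$ maps non-trivially to an irreducible subquotient of $Q$. Write $Y\subset\tau_0\rtimes Y_0$ with $Y_0$ a discrete series. By the geometric lemma, this subquotient is $\delta\otimes Y'$ for a summand $Y'$ of $\tau_0\rtimes Y_0$.

We cannot have $0<i<p$. Indeed, by (a) the exponents of $\GL_{p-i}$ in such a piece are non-negative, whereas they are negative in the opposite Jacquet module of $\delta$. Hence $i=p$, and $\CB(X,Y')\ne0$.

Corollary~\ref{cor-MW} now gives $\CB(X_0,Y')\ne0$. With \eqref{eq-one}, it also gives $\dim\CB(X_0,\tau_0\rtimes Y_0)\le1$. Therefore $Y'\cong Y$.
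\end{proof}

\begin{proposition}\label{prop-local}
Let $\pi$ and $\sigma$ be irreducible tempered representations of $\Orth(V)$ and $\Orth(W)$ with $\CB(\pi,\sigma)\ne0$. Suppose that $E=E(\phi_\sigma,\phi_\pi;\sigma)$ is unitary. Put $\Sigma=X(\phi_\sigma;\pi)$, and let $\varepsilon(\iota)$ be the product of the central signs of $E$ and $\Sigma$. Then every irreducible subquotient $\Sigma'$ of $J^\varepsilon_{U'}E$ with $J_W\Sigma'\ne0$ is isomorphic to $\Sigma$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop-dE}, we may apply Proposition~\ref{prop-double}(1) to $E$. The module $r_kE$ has the quotient $(\phi_\sigma\nu^{-1}\times\phi_\pi\nu^{-1/2})\otimes\sigma$, whose first factor is irreducible and generic. By the geometric lemma, all other constituents have a strictly larger exponent. The center of $\GL_k$ acts on $\Wh(r_kE)$ by a single character, so these constituents do not contribute. Thus $J_WJ^\varepsilon_{U'}E\cong\sigma$ is irreducible.

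By exactness, $J^\varepsilon_{U'}E$ has, up to isomorphism, at most one irreducible subquotient that is not killed by $J_W$. It remains to show that $\Sigma$ is such a subquotient.

Proposition~\ref{prop-lift} gives $\CB(\Sigma,\sigma)\ne0$, so $J_W\Sigma\ne0$. It also shows that $J_VX(\phi_\pi;\sigma)$ maps onto $\pi$. Now $E\subset\phi_\sigma\nu^{-1}\rtimes X(\phi_\pi;\sigma)$. By Proposition~\ref{prop-constant}(1), $r_{2m}J_{U'}E$ maps onto $\phi_\sigma\nu^{-1/2}\otimes\pi$. We obtain a non-zero map $J_{U'}E\to\phi_\sigma\nu^{-1/2}\rtimes\pi$, and its image contains $\Sigma$. The map factors through $J^\varepsilon_{U'}E$, since $\iota=(-1_U)(-1_{U'})$.
\end{proof}

\section{The non-vanishing of the twisted automorphic descent}\label{s-nonvanishing}

We first show that certain representations cannot be cuspidal. Let $A$, $B$ and $\pi$ be as in Theorem~\ref{thm-main}(3).

\begin{proposition}\label{prop-noncusp}
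If $B'\subset B$ is non-empty, then no cuspidal representation $\Sigma_0$ of $\Orth(V\oplus\HH^{\deg B'})(\A)$ is isomorphic to $\otimes_vX(B'_v;\pi_v)$.
\end{proposition}

\begin{proof}
Let $\tau$ be a cuspidal summand of $B'$. We show that $M(s,\tau,\Sigma_0)$ would have a double pole at $s=\half$, contrary to \eqref{eq-simple}.

The representation $\Sigma_{0,v}$ is the image of $M(\half,B'_v,\pi_v)$. Composing $M(s,\tau_v,\Sigma_{0,v})$ with this map gives the standard operator
\[
\tau_v\nu^s\times B'_v\nu^{1/2}\rtimes\pi_v\to\tau_v\nu^{-s}\times B'_v\nu^{-1/2}\rtimes\pi_v .
\]
We can factor it in another way. First exchange $\tau_v\nu^s$ and $B'_v\nu^{1/2}$. At $s=\half$ this step has a pole of the same order as $L(s-\half,\tau_v\times B'_v)$, with invertible leading term. Then apply the operator for the maximal parabolic subgroup, which is holomorphic and non-zero at $s=\half$. Hence
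\[
L(s-\half,\tau_v\times B'_v)^{-1}M(s,\tau_v,\Sigma_{0,v})
\]
is holomorphic and non-zero at $s=\half$, for every $v$.

By the Gindikin--Karpelevich formula, the global operator therefore has at $s=\half$ the same order as the quotient of complete $L$-functions
\[
\frac{L(s-\half,\tau\times B')\,L(s,\tau\times A)\,L(2s,\tau,\Sym^2)}
{L(s+\frac32,\tau\times B')\,L(s+1,\tau\times A)\,L(2s+1,\tau,\Sym^2)} .
\]
The denominator is finite and non-zero there. The first and third factors of the numerator have simple poles. The second is non-zero because $L(\half,A\times B)\ne0$. The pole is thus double.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(3)]
Put $\CE=\CE(A,B)$ and $\Sigma_v=X(B_v;\pi_v)$. Define $\varepsilon_v$ as in Proposition~\ref{prop-local}. The character $\varepsilon=\otimes\varepsilon_v$ is automorphic, because $\pi$ is trivial on $-1\in\Orth(V)(F)$.

By \eqref{eq-small} and Propositions~\ref{prop-residue} and \ref{prop-double}(2), we have $\CD_W\CD^\varepsilon_{U'}(\CE)\ne0$. By Proposition~\ref{prop-tower}, there is an irreducible summand $\Sigma'$ of $\CD^\varepsilon_{U'}(\CE)\subset\CD(B)$ with $\CD_W(\Sigma')\ne0$. Each $\Sigma'_v$ is a quotient of $J_{U'}^{\varepsilon_v}\CE_v$ and satisfies $J_W\Sigma'_v\ne0$. Proposition~\ref{prop-local} gives $\Sigma'_v\cong\Sigma_v$ for all $v$.

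Let $p\ge0$ be maximal such that $\Sigma'$ has a non-zero constant term along $P_p$. This constant term is cuspidal in the orthogonal variable. By Proposition~\ref{prop-tower}, there are a subsum $B'\subset B$, an irreducible cuspidal representation $\Sigma_0\subset\CD(B')$, and an embedding
\[
\Sigma'\subset(B-B')\nu^{-1/2}\rtimes\Sigma_0 .
\]

By (a), $\Sigma_{0,v}$ is a subquotient of $B'_v\nu^{-1/2}\rtimes\pi_v$. So its Langlands subrepresentation data have exponents at least $-\half$. Adjoining $(B-B')_v\nu^{-1/2}$ to these data gives the data of $\Sigma_v$. By uniqueness of Langlands data, $\Sigma_{0,v}\cong X(B'_v;\pi_v)$.

Proposition~\ref{prop-noncusp} now forces $B'=\emptyset$. Hence $\Sigma_0\cong\pi$, and $\Sigma_0\subset\CD(\emptyset)=\CD_V(\CE_{A\otimes\sigma})$.
\end{proof}

\section{Application to the global Gan--Gross--Prasad conjecture}\label{s-GGP}

\begin{proof}[Proof of Theorem~\ref{thm-GGP}]
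Let $A$ and $B$ be the parameters of $\pi$ and $\sigma$, given by Lemma~\ref{lem-global}. By Theorem~\ref{thm-main}, the descent $\CD_V(\CE_{A\otimes\sigma})$ contains a cuspidal representation isomorphic to $\pi$. Let $\pi'$ be its complex conjugate. Then $\pi'\cong\pi^\vee\cong\pi$, and the Bessel period is non-zero on $\CE_{A\otimes\sigma}\otimes\pi'$.

The integration is over a compact set, so it commutes with taking residues. Hence $\pi'$ has a non-zero period against the Eisenstein series that defines $\CE_{A\otimes\sigma}$. By Corollary~\ref{cor-unfold}, the period is non-zero on $\pi'\otimes\sigma$. If $\pi$ occurs with multiplicity one, then $\pi'=\pi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-SO}]
Let $\sigma^c$ be the conjugate of $\sigma$. By inducing, we find an irreducible cuspidal representation $\tilde\sigma$ of $\Orth(W)(\A)$ whose forms restrict to forms in $\sigma+\sigma^c$. Let $\pi_v^\pm$ be the extension of $\pi_v$ to $\Orth(V)(F_v)$ with central sign $\pm1$. The Bessel functionals on $\pi_v\otimes\tilde\sigma_v$ for the special orthogonal groups form the space
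\[
\CB(\pi_v^+,\tilde\sigma_v)\oplus\CB(\pi_v^-,\tilde\sigma_v).
\]
By assumption, one of the two summands is non-zero.

At almost every place the first summand is non-zero. To see this, use Corollary~\ref{cor-MW} with an unramified $\tau$ to reduce to spherical tempered representations in corank one. There the integral of matrix coefficients converges, and it is non-zero on spherical vectors \cite[Proposition 1.1 and Theorem 1.2]{II}. These two statements reduce to integrals of zonal spherical functions. By the Cartan decomposition and Macdonald's formula, such integrals depend only on the Satake parameters and the size of the residue field. So they hold in positive characteristic as well.

At some place $\sigma_v\not\cong\sigma_v^c$. There $\tilde\sigma_v\cong\tilde\sigma_v\otimes\det$, so both summands are non-zero. We can therefore choose distinguished extensions of the $\pi_v$ whose signs are almost all $+1$ and have product $+1$. They define a cuspidal extension of $\pi$, to which Theorem~\ref{thm-GGP} applies.

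The period for the full orthogonal groups is an average of periods for the special orthogonal groups. Hence the latter period is non-zero on $\pi'\otimes\sigma$ or on $\pi'\otimes\sigma^c$, for some cuspidal $\pi'\cong\pi$. Conjugation by a rational reflection of the smaller space preserves the period and $\pi'$, and it exchanges $\sigma$ and $\sigma^c$. This completes the proof.
\end{proof}

\end{document}
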